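\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cob}{\mathscr{D}}
\newcommand{\eps}{\varepsilon}

\title[Differentiable sub-actions for hyperbolic systems]{Differentiable sub-actions for hyperbolic systems and failure of the smooth positive Liv\v{s}ic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how smooth a sub-action can be chosen for a hyperbolic diffeomorphism or flow. The best regularity known so far is Lipschitz. We prove that every $C^1$ function has a $C^1$ sub-action, and that for $C^2$ data the derivative of the sub-action can be taken H\"older, with an explicit exponent. This exponent is optimal for surface diffeomorphisms and three-dimensional flows. For geodesic flows of negatively curved surfaces, the optimal modulus of continuity of the derivative is $t\log(1/t)$. We also show that on every nontrivial basic set, in any dimension, some $C^\infty$ function has no sub-action of class $C^{2+\eps}$ for any $\eps>0$.
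\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed smooth manifold. By a $C^r$ {\bf system} on $M$ we mean either a $C^r$ diffeomorphism $T$, or the flow $(\phi_t)$ of a $C^r$ vector field $X$. In the second case we write $T=\phi_1$. The coboundary of a function $u$ is
\[
\cob u:=u\circ T-u\quad\text{for a diffeomorphism},\qquad \cob u:=Xu\quad\text{for a flow}.
\]
Let $\Lambda$ be a non-empty compact locally maximal hyperbolic set, with non-zero stable and unstable bundles $E^s$ and $E^u$. For a flow it is understood that $X$ has no zero on $\Lambda$. The Anosov case is $\Lambda=M$. For a continuous $f:M\to\R$, let $\beta(f)$ be the maximum of $\int f\,d\mu$ over the invariant probability measures on $\Lambda$. A continuous function $u$ on $M$, differentiable along orbits in the case of a flow, is a {\bf sub-action} of $f$ if
\[
f\le\beta(f)+\cob u\quad\text{on a neighborhood of }\Lambda .
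\]
Sub-actions locate the measures attaining $\beta(f)$, which makes them a main tool of ergodic optimization; see the surveys \cite{Boc18,Jen19}. Their existence is known as {\bf Ma\~n\'e's lemma}. It is also called the {\bf positive Liv\v{s}ic theorem}, because it says that a function with non-negative averages on all periodic orbits is cohomologous to a non-negative function.

H\"older sub-actions for H\"older functions were constructed by Lopes and Thieullen \cite{LT03,LT05} and by Pollicott and Sharp \cite{PS04}. Lipschitz sub-actions for Lipschitz functions are due to Bousch \cite{Bou11} and Su, Thieullen and Yu \cite{STY24} for maps, and to Su and Thieullen \cite{ST22} for flows. At the low end of the scale, Jenkinson and Zhao \cite{JZ26} recently showed that the Dini condition is the exact requirement for continuous sub-actions.

This paper concerns the high end. For transitive Anosov systems the Liv\v{s}ic \emph{equation} has smooth solutions for smooth data, by de la Llave, Marco and Moriy\'on \cite{LMM86}. In Lagrangian dynamics the analogues of sub-actions can be chosen $C^1$, by Fathi and Siconolfi \cite{FS04}, and even $C^{1,1}$, by Bernard \cite{Ber07}. So one may ask whether smoother data give sub-actions that are better than Lipschitz, and whether smooth data give smooth ones. For the doubling map the answer is negative: Bousch and Jenkinson \cite{BJ02} found a trigonometric polynomial with no $C^1$ sub-action. In view of this example, Lipschitz regularity is described in \cite[\S 1]{ST22} as optimal in some sense. The doubling map is not invertible, however. For Anosov diffeomorphisms and flows we know of no earlier result beyond Lipschitz, in either direction.

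We answer both questions. The first answer is positive. It involves a number $\theta_*\in(0,1]$ which compares the rates of contraction and expansion on $\Lambda$, and the notion of a \emph{balanced} set; see Definition~\ref{defn:theta}. Hyperbolic sets of area-preserving surface diffeomorphisms and of volume-preserving three-dimensional flows are balanced. So are the geodesic flows of real hyperbolic manifolds.

\begin{thmA}
If the system and $f$ are $C^1$, then $f$ has a $C^1$ sub-action. If they are $C^2$, then $f$ has a sub-action which is $C^{1+\theta}$ for every $\theta<\theta_*$. If moreover $\Lambda$ is balanced, then $f$ has a sub-action whose derivative has modulus of continuity $O(t\log(1/t))$.
\end{thmA}

In particular, the infimum in the formula $\beta(f)=\inf_{u\in C^1}\max_\Lambda(f-\cob u)$, which underlies the auxiliary function method \cite{TGD18}, is attained for hyperbolic systems.

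The second answer is negative, for every system. We call $\Lambda$ a {\bf nontrivial basic set} if it is transitive and is not a single periodic orbit.

\begin{thmB}
Let $\Lambda$ be a nontrivial basic set of a $C^\infty$ system.
\begin{itemize}
\item[(i)] Some $f\in C^\infty(M)$ has no sub-action of class $C^{2+\eps}$, for any $\eps>0$.
\item[(ii)] If $\dim E^s=\dim E^u=1$, then for every $\theta>\theta_*$, some $f\in C^\infty(M)$ has no $C^{1+\theta}$ sub-action.
\item[(iii)] If in addition $\Lambda$ is balanced, then some $f\in C^\infty(M)$ has no sub-action whose derivative has modulus of continuity $o(t\log(1/t))$.
\end{itemize}
\end{thmB}

Thus the Fathi--Siconolfi theorem carries over to hyperbolic dynamics, while for the geodesic flow of a negatively curved surface Bernard's theorem fails by exactly a logarithm.

As in \cite{Bou11,STY24,ST22}, we prove Theorem~A by maximizing Birkhoff sums along pseudo-orbits with a charge for each jump. In those papers the charge is proportional to the length of the jump, and this limits the outcome to Lipschitz. We compute the first-order effect of a jump exactly, by means of a canonical $1$-form on $\Lambda$, so that only a higher-order term has to be charged. This produces a semiconvex and a semiconcave barrier, and a differentiable sub-action is inserted between them.

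Theorem~A is proved in \S\ref{se:reg}: the precise statements are in \S\ref{sse:state}, and their proofs in \S\ref{sse:main} and \S\ref{sse:form}. Theorem~B is proved in \S\ref{se:obs}. After a reduction to return maps in \S\ref{sse:return}, we treat parts (ii) and (iii) in \S\ref{sse:low} and part (i) in \S\ref{sse:all}.

We use the following conventions.
\begin{itemize}
\item $C$ denotes a positive constant, and $\lambda$ a constant in $(0,1)$. Both may change from line to line.
\item A {\bf modulus} is a continuous, concave, non-decreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. A map $v$ is $\omega$-continuous if $|v(x)-v(y)|\le C\omega(|x-y|)$, and it is $C^{1,\omega}$ if its derivative is $\omega$-continuous.
\item Given $\omega$, we put $\Omega(t):=t\omega(t)$. Then $\Omega(at)\le\max\{a,a^2\}\Omega(t)$ and $s\omega(t)\le\Omega(s)+\Omega(t)$, and $t^2\le C\Omega(t)$ for bounded $t$.
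\item $C^{1+\alpha}$, $0<\alpha<2$, is the usual H\"older class, understood as $C^{1,1}$ if $\alpha=1$.
\item For standard facts on hyperbolic sets we refer to \cite{KH95,FH19}.
\end{itemize}

\section{Existence of differentiable sub-actions}\label{se:reg}

In this section the system and $f$ are at least $C^1$, and we normalize $\beta(f)=0$. Put
\[
F:=f\quad\text{for a diffeomorphism},\qquad F:=\int_0^1f\circ\phi_t\,dt\quad\text{for a flow}.
\]
The two cases are treated together. For a diffeomorphism, all terms containing $X$ or the time shifts $\tau_i$ below are to be omitted.

We embed $M$ in a Euclidean space $\E$. Maps defined on $M$ are extended to $\E$ by composing with the nearest point projection and multiplying by a cut-off function equal to $1$ near $M$. At a point of $M$, their derivatives then vanish on normal vectors.

\subsection{Statement of results}\label{sse:state}

For $x\in\Lambda$, let $p_x$ be the linear form on $\E$ which vanishes on normal vectors and satisfies $p_x(X(x))=f(x)$ and
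\[
p_x(v)=-\sum_{n\ge0}dF(DT^nv)\ \ (v\in E^s_x),\qquad p_x(v)=\sum_{n\ge1}dF(DT^{-n}v)\ \ (v\in E^u_x).
\]
We call $p$ the {\bf canonical form} of $f$. The series converge uniformly, so $p$ is continuous on $\Lambda$. Checking each summand of the splitting gives
\begin{equation}\label{eq:p}
p_{Tx}\circ D_xT-p_x=dF_x,\qquad x\in\Lambda .
\end{equation}
This is where invertibility is needed. For an expanding map, the second series would depend on the choice of a backward orbit.

The main result of this section says that the derivative of a sub-action can be made as regular as $p$.

\begin{thm}\label{thm:main}
Let $\omega$ be a modulus. Suppose that $p$, $df$ and $DT$ are $\omega$-continuous. For a flow, suppose the same of $D\phi_t$, uniformly in $t\in[0,1]$. Then $f$ has a sub-action $u$ such that $u$ and $\cob u$ are $C^{1,\omega}$.
\end{thm}

\begin{defn}\label{defn:theta}
For $\theta\in[0,1]$ and $n\ge1$, let
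\[
b_n(\theta):=\max_{x\in\Lambda}\max\big\{\|DT^n|E^s_x\|\,\|D_xT^n\|^\theta,\ \|DT^{-n}|E^u_x\|\,\|D_xT^{-n}\|^\theta\big\}.
\]
Let $\theta_*$ be the supremum of those $\theta$ for which $b_n(\theta)<1$ for some $n$. We say that $\Lambda$ is {\bf balanced} if $\sup_nb_n(1)<\infty$.
\end{defn}

The quantity $b_n(\theta)$ is submultiplicative in $n$ and log-convex in $\theta$, and $b_n(0)\to0$. Hence $\theta_*>0$, we have $b_n(\theta)\to0$ for every $\theta<\theta_*$, and $\theta_*=1$ for balanced sets.

\begin{prop}\label{prop:form}
Suppose that the system and $f$ are $C^2$. Then $p$ is $\theta$-H\"older for every $\theta<\theta_*$. If $\Lambda$ is balanced, then $p$ has modulus of continuity $O(t\log(1/t))$.
\end{prop}

\begin{proof}[Proof of Theorem~A]
For $C^1$ data, the maps in the hypothesis of Theorem~\ref{thm:main} are uniformly continuous, so they admit a common modulus $\omega$. For $C^2$ data and $\theta<\theta_*$, they have a common $\theta$-H\"older constant $C_\theta\ge1$ by Proposition~\ref{prop:form}, and we take $\omega(t)=\inf_{0<\theta<\theta_*}C_\theta t^\theta$. In the balanced case we take $\omega(t)=t(1+\log(1/t))$ for $t\le1$, and $\omega(t)=1$ for $t\ge1$.
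\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sse:main}

Extend $p$ to an $\omega$-continuous map $\E\to\E^*$, by applying McShane's extension to each coordinate. Let $V_\delta$ be the closed $\delta$-neighborhood of $\Lambda$ in $M$. The dynamical part of the proof is the following inequality.

\begin{prop}\label{prop:pseudo}
There exist $\delta,K>0$ with the following property. If $(x_i)_{i\in\Z/n\Z}$ are points of $V_\delta$, and the jumps $e_i:=x_{i+1}-Tx_i$ satisfy $|e_i|\le\delta$, then
\[
\sum_i\big(F(x_i)+p_{x_{i+1}}(e_i)\big)\le K\sum_i\Omega(|e_i|).
\]
\end{prop}

\begin{proof}
Let $\eps>0$ be small. The constants below do not depend on $\eps$ or $n$. By the shadowing lemma for periodic pseudo-orbits and local maximality, if $\delta$ is small enough there are $z_i\in\Lambda$ and $\tau_i\in\R$, $i\in\Z/n\Z$, such that
\[
z_{i+1}=\phi_{\tau_i}(Tz_i),\qquad r_i:=|w_i|+|\tau_i|\le\eps,\quad\text{where }w_i:=x_i-z_i .
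\]
For a flow, we may slide $z_i$ to the point closest to $x_i$ on a short arc of its orbit, and so assume $w_i\perp X(z_i)$. We have $w_{i+1}=(Tx_i-Tz_i)+(Tz_i-z_{i+1})+e_i$, and hence
\begin{equation}\label{eq:lin}
w_{i+1}=D_{z_i}T(w_i)-\tau_iX(z_{i+1})+e_i+O(\Omega(r_i)).
\end{equation}

We first claim that
\begin{equation}\label{eq:sum}
\sum_i\Omega(r_i)\le C\sum_i\Omega(|e_i|).
\end{equation}
For a flow, $D\phi_{1+\tau}-DT=O(|\tau|)$ by the variational equation. So \eqref{eq:lin} remains true with $D\phi_{1+\tau_i}$ in place of $DT$, and this map sends the splitting at $z_i$ to the splitting at $z_{i+1}$. Project the equation to $E^s$ and $E^u$, and iterate it backward and forward respectively. Viewing all sequences as periodic sequences on $\Z$, we get
\[
|w_i^s|+|w_i^u|\le C\sum_{j\in\Z}\lambda^{|i-j|}\big(|e_j|+\omega(\eps)r_j\big).
\]
The normal component of $w_i$ is $O(|w_i|^2)$, and $w_i\perp X(z_i)$. Hence $|w_i|\le C(|w_i^s|+|w_i^u|)$. Equation \eqref{eq:lin} then bounds $|\tau_i|$, so the last display also holds with $r_i$ on the left.

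Fix $\kappa\in(\lambda,1)$. For a periodic sequence $a$, put $a_i^*:=\max_j\kappa^{|i-j|}|a_j|$. We have shown that $r_i\le C(e_i^*+\omega(\eps)r_i^*)$. Since $(a^*)^*=a^*$, the same bound holds for $r_i^*$. For small $\eps$ this gives $r_i\le Ce_i^*$, and therefore
\[
\Omega(r_i)\le C\sum_{j\in\Z}\kappa^{|i-j|}\Omega(|e_j|).
\]
Summing over a period proves \eqref{eq:sum}.

Now apply $p_{z_{i+1}}$ to \eqref{eq:lin}. Since $p_{z_{i+1}}-p_{Tz_i}=O(\omega(r_i))$, identity \eqref{eq:p} gives
\[
p_{z_{i+1}}(w_{i+1})-p_{z_i}(w_i)=dF_{z_i}(w_i)-\tau_if(z_{i+1})+p_{z_{i+1}}(e_i)+O(\Omega(r_i)).
\]
The left side sums to zero, and $dF_{z_i}(w_i)=F(x_i)-F(z_i)+O(\Omega(r_i))$. Thus
\[
\sum_i\big(F(x_i)+p_{z_{i+1}}(e_i)\big)\le\sum_i\big(F(z_i)+\tau_if(z_{i+1})\big)+C\sum_i\Omega(r_i).
\]
Up to $O(\sum\tau_i^2)$, the first sum on the right is the sum or integral of $f$ along a periodic orbit in $\Lambda$, which is non-positive. Replacing $p_{z_{i+1}}$ by $p_{x_{i+1}}$ changes the $i$-th term on the left by at most $C\omega(r_{i+1})|e_i|\le C\Omega(r_{i+1})+C\Omega(|e_i|)$. The proposition now follows from \eqref{eq:sum}.
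\end{proof}

The analytic part of the proof uses a constant of semiconvexity. For $v:\E\to\R$, $h\in\E$ and $t\in[0,1]$, put
\[
A_{t,h}v(x):=(1-t)v(x-th)+tv(x+(1-t)h).
\]
Let $\eta(v)\in[0,\infty]$ be the infimum of those $a\ge0$ for which
\[
v\le A_{t,h}v+a\,t(1-t)\Omega(|h|)\quad\text{for all }t,h.
\]
Such a constant does not increase when a supremum is taken. For $\omega(t)=t$, this property was used by Gao \cite{Gao21} to prove that calibrated sub-actions of $x\mapsto dx$ are semiconvex.

\begin{lem}\label{lem:eta}
\mbox{}
\begin{itemize}
\item[(a)] $\eta(\sup_iv_i)\le\sup_i\eta(v_i)$ whenever $\sup_i v_i$ is finite, and $\eta(A_{t,h}v+c)\le\eta(v)$ for $c\in\R$.
\item[(b)] If $|dv_x-dv_y|\le a\,\omega(|x-y|)$ for all $x,y$, then $\eta(\pm v)\le a$.
\item[(c)] If $v$ is locally bounded and $\eta(\pm v)\le a<\infty$, then $v$ is $C^{1,\omega}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) holds because the operators $A_{t,h}$ are monotone and commute. Part (b) follows from
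\[
A_{t,h}v(x)-v(x)=t(1-t)\int_0^1\big(dv_{x+s(1-t)h}-dv_{x-sth}\big)(h)\,ds .
\]
In (c) we have $|A_{t,h}v-v|\le a\,t(1-t)\Omega(|h|)$. Taking $|h|=1$ shows that $v$ is locally Lipschitz. A mollification $\tilde v$ of $v$ satisfies the same inequality. Dividing it by $t$ and letting $t\to0$ gives
\[
|\tilde v(x+h)-\tilde v(x)-d\tilde v_x(h)|\le a\,\Omega(|h|).
\]
Apply this to the pairs of points $(x,y)$, $(y,y+h)$ and $(x,y+h)$, where $|h|=|x-y|$. We obtain $|d\tilde v_x-d\tilde v_y|\le6a\,\omega(|x-y|)$, and the Arzel\`a--Ascoli theorem finishes the proof.
\end{proof}

The next lemma is a form of Ilmanen's insertion lemma with a general modulus. The argument is known; see \cite{FZ10,Kry18,AM20}, and \cite{BZ13} for the role of such insertions in weak KAM theory. We include it because we need this particular statement.

\begin{lem}\label{lem:insert}
Let $A,B\subset\E$ be non-empty. Let $G:A\to\R$ and $g:B\to\R$ satisfy
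\begin{equation}\label{eq:Gg}
G(z)+p_y(y-z)-K\Omega(|y-z|)\le g(y),\qquad z\in A,\ y\in B.
\end{equation}
Then there is a $C^{1,\omega}$ function $u$ on $\E$ with $u\ge G$ on $A$ and $u\le g$ on $B$.
\end{lem}

\begin{proof}
Put $\Phi(h):=\int_0^{|h|}\omega$. By concavity of $\omega$, the function $\Phi$ is $C^{1,\omega}$ and $\Phi(h)\ge\Omega(|h|)/2$. For $z\in A$ and $y\in B$, define
\begin{align*}
v^-_z(x)&:=G(z)+p_z(x-z)-K_1\Phi(x-z),\\
v^+_y(x)&:=g(y)+p_y(x-y)+K_1\Phi(x-y).
\end{align*}
Let $\rho=\max\{|x-y|,|x-z|\}$, so that $|y-z|\le2\rho$. By \eqref{eq:Gg},
\[
v_z^-(x)-v_y^+(x)\le K\Omega(2\rho)+(p_z-p_y)(x-z)-\tfrac12K_1\Omega(\rho)\le\big(C-\tfrac12K_1\big)\Omega(\rho).
\]
So for large $K_1$, every $v_z^-$ lies below $v^+:=\inf_yv_y^+$. By Lemma~\ref{lem:eta} there is $a<\infty$ such that $\eta(-v^+)\le a$ and $\eta(v_z^-)\le a$ for all $z$.

Let $u$ be the supremum of all functions $v\le v^+$ with $\eta(v)\le a$. Then $\eta(u)\le a$ and $v_z^-\le u\le v_y^+$. In particular $u$ is locally bounded, $u\ge G$ on $A$, and $u\le g$ on $B$. Given $t$ and $h$, consider
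\[
v:=A_{t,h}u-a\,t(1-t)\Omega(|h|).
\]
It satisfies $\eta(v)\le a$. It also satisfies $v\le v^+$, because $u\le v^+$ and $\eta(-v^+)\le a$. Hence $v\le u$. This means that $\eta(-u)\le a$, so $u$ is $C^{1,\omega}$ by Lemma~\ref{lem:eta}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta,K$ from Proposition~\ref{prop:pseudo}, and write $V=V_\delta$. For $x,y\in V$ put
\[
c(x,y):=F(x)+p_y(y-Tx)-K\Omega(|y-Tx|).
\]
A \emph{chain} is a sequence $x_0,\dots,x_n$ in $V$, $n\ge0$, with $|x_{i+1}-Tx_i|\le\delta/2$. Its \emph{weight} is $\sum_{i<n}c(x_i,x_{i+1})$.

Weights are bounded above. To see this, partition $V$ into $m$ sets of diameter at most $\delta/2$. Given a chain, let $j$ be the last index such that $x_j$ is in the same set as $x_0$. If $j>0$, then Proposition~\ref{prop:pseudo} applies to the cycle $x_0,\dots,x_{j-1}$, so the weight of $x_0,\dots,x_j$ is at most $2\sup|c|$. The rest of the chain, from $x_{j+1}$ on, avoids the set containing $x_0$. By induction, the total weight is at most $3m\sup|c|$.

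Let $g(y)$ be the supremum of the weights of chains ending at $y$. Then $g$ is non-negative and bounded, and $g(x)+c(x,y)\le g(y)$ whenever $|y-Tx|\le\delta/2$. Keeping $g$ fixed and enlarging $K$, we get this inequality for all $x,y\in V$. This is \eqref{eq:Gg} with $A=T(V)$, $B=V$ and $G=(g+F)\circ T^{-1}$. The function $u$ given by Lemma~\ref{lem:insert} satisfies
\[
u(x)+F(x)\le g(x)+F(x)=G(Tx)\le u(Tx),\qquad x\in V .
\]
This proves the theorem for a diffeomorphism. For a flow, put
\[
\bar u:=\int_0^1\Big(u\circ\phi_t-\int_0^tf\circ\phi_s\,ds\Big)dt .
\]
Then $\bar u$ is $C^{1,\omega}$. So is $X\bar u=(u\circ T-u-F)+f$, which is at least $f$ on $V$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:form}}\label{sse:form}

Fix $x,y\in\Lambda$. Write
\[
d_n:=|T^nx-T^ny|,\qquad q_n:=p_{T^ny}-p_{T^nx},\qquad s_n:=\|DT^n|E^s_x\| .
\]
On $X(x)$ and on unit normal vectors at $x$, the form $q_0$ is $O(d_0)$ by the definition of $p$. By \eqref{eq:p} we have $q_{n+1}\circ D_{T^nx}T-q_n=O(d_n)$. Since the $q_n$ are bounded, telescoping gives
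\[
\|q_0|E^s_x\|\le C\sum_{n\ge0}s_nd_n .
\]
The same holds for $E^u_x$ with $T^{-1}$ in place of $T$. By symmetry it suffices to estimate the sum above.

Let $\theta<\theta_*$. Choose $N$ with $b_N(0)<\frac12$ and $b_N(\theta)<\frac12$. Since $d_N\le\|D_xT^N\|d_0+Cd_0^2$, there is $\delta>0$ such that $s_Nd_N^\theta\le\frac12d_0^\theta$ whenever $d_0\le\delta$. With $\bar d_n:=\min\{d_n,\delta\}$, it follows that $s_N\bar d_N^{\,\theta}\le\frac12\bar d_0^{\,\theta}$ for all $x,y$. Iterating, we get
\[
s_nd_n\le Cs_n\bar d_n^{\,\theta}\le C2^{-n/N}d_0^\theta ,
\]
which proves the first assertion.

Now let $\Lambda$ be balanced. Put $L_n(x):=\|D_xT^n\|$, and let $m_n(x):=\|DT^{-n}|E^u_{T^nx}\|^{-1}$ be the least expansion of $DT^n$ on $E^u_x$. Then
\[
m_n(x)\le L_n(x)\le C/s_n\le C\|D_{T^nx}T^{-n}\|\le Cm_n(x).
\]
The sequence $m_n$ is supermultiplicative and grows exponentially. Writing $L_n=L_n(x)$, we deduce for $k\le n$ that
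\[
L_{n-k}(T^kx)\le CL_n/L_k,\qquad L_k\le C\lambda^{n-k}L_n .
\]
Linearizing $T$ along the orbit of $x$ therefore gives
\[
d_n\le L_nd_0+C\sum_{k<n}\frac{L_n}{L_k}\,d_k^2 .
\]
If $L_nd_0$ is below a small constant, then so is $\sum_{k<n}L_kd_0$, and induction on $k\le n$ yields $d_k\le2L_kd_0$. Otherwise $d_n\le CL_nd_0$ holds simply because $M$ is bounded. In both cases $s_nd_n\le Cd_0$. Hence
\[
\sum_{n\ge0}s_nd_n\le C\sum_{n\ge0}\min\{d_0,\lambda^n\}\le Cd_0\big(1+|\log d_0|\big).\qquad\square
\]

\section{Obstructions to higher regularity}\label{se:obs}

From now on the system is $C^\infty$ and $\Lambda$ is a nontrivial basic set. Periodic orbits are then dense in $\Lambda$, and each of them has a homoclinic orbit in $\Lambda$. All our examples rest on one fact: along an orbit on which the sub-action inequality is an equality, the derivative of the sub-action is prescribed.

\subsection{Reduction to return maps}\label{sse:return}

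Let $S_*$ be a small open coordinate ball or box in $M$ for a diffeomorphism, and in a smooth hypersurface transverse to $X$ for a flow. A {\bf section} is an open subset $S\subset S_*$. We denote by $P$ the first return map to $S$.

A compact set $Z\subset S\cap\Lambda$ is called {\bf returning} if $P(Z)=Z$, the return time is bounded on $Z$, and the orbit of $Z$ meets $\overline{S_*}$ only in $Z$. Then $P$ is a smooth embedding near $Z$, and $Z$ is a hyperbolic set for $P$. Its splitting is again denoted by $E^s\oplus E^u$.

Every $\Psi\in C_c^\infty(S)$ has a {\bf lift} $\hat\Psi\in C^\infty(M)$. For a diffeomorphism, it is the extension by zero. For a flow, fix a flow box $\{\phi_tx:x\in S_*,\ 0<t<t_0\}$ and a smooth function $\varrho$ supported in $(0,t_0)$ with $\int\varrho=1$. Put $\hat\Psi(\phi_tx)=\varrho(t)\Psi(x)$ in the box, and $\hat\Psi=0$ elsewhere. In both cases the sum or integral of $\hat\Psi$ from $x\in S$ to $Px$ equals $\Psi(x)$. Thus, if $\beta(\hat\Psi)=0$ and $u$ is a sub-action of $\hat\Psi$, then the restriction of $u$ to $S_*$ satisfies
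\begin{equation}\label{eq:sec}
\Psi\le u\circ P-u\quad\text{near }Z .
\end{equation}

\begin{lem}\label{lem:contact}
Let $u\in C^1(S_*)$ satisfy \eqref{eq:sec}, with equality along an orbit $z_k=P^kz$, $k\in\Z$, in $Z$. Then for every $n\in\Z$,
\[
du_{z_n}=\sum_{k<n}d\Psi_{z_k}\circ DP^{k-n}\ \text{ on }E^u,\qquad
du_{z_n}=-\sum_{k\ge n}d\Psi_{z_k}\circ DP^{k-n}\ \text{ on }E^s .
\]
\end{lem}

\begin{proof}
Each $z_k$ is a local minimum of $u\circ P-u-\Psi$, so $du_{z_{k+1}}\circ DP-du_{z_k}=d\Psi_{z_k}$. Since $du$ is bounded on $Z$, the formulas follow by telescoping.
\end{proof}

To control $\beta$ we penalize orbits that leave a neighborhood of $Z$. Let $U$ be a small open neighborhood of $Z$, so that $P$ is smooth on $U$ and $P(U)$ is relatively compact in $S$. Fix $H\in C_c^\infty(S)$ such that $H\ge0$, $H=1$ on $P(U)\setminus U$, and $H=0$ near $Z$.

\begin{lem}\label{lem:local}
Let $\Psi\in C_c^\infty(U)$ and $A\ge0$. Suppose that $\sum_{k<n}\Psi(P^kx)\le A$ whenever $x,\dots,P^{n-1}x\in U$. Then $\beta(\hat\Psi-A\hat H)\le0$.
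\end{lem}

\begin{proof}
Consider the successive visits of an orbit to $S$. Visits outside $U$ contribute non-positive terms to the sum of $\Psi-AH$. Each maximal run of visits in $U$ contributes at most $A$, and if the run ends, the next visit contributes $-A$. So all partial sums are at most $A$.
\end{proof}

\subsection{Sharpness in the lowest dimension}\label{sse:low}

In this subsection $\dim E^s=\dim E^u=1$. For a periodic orbit $\gamma\subset\Lambda$ with Lyapunov exponents $-\chi_s<0<\chi_u$, put
\[
\rho(\gamma):=\min\{\chi_s/\chi_u,\ \chi_u/\chi_s\}.
\]

\begin{prop}\label{prop:loop}
Suppose that both multipliers of $\gamma$ are positive. Then there is $f\in C^\infty(M)$ with no $C^{1+\theta}$ sub-action for any $\theta\in(\rho(\gamma),1]$. If $\rho(\gamma)=1$, then no sub-action of $f$ has a derivative with modulus of continuity $o(t\log(1/t))$.
\end{prop}

\begin{proof}
Let $0<\lambda_s<1<\lambda_u$ be the multipliers, and let $P_0$ be the local return map at a point $O\in\gamma$. Choose smooth coordinates $(\xi,\zeta)$ at $O$ in which the local stable and unstable manifolds of $P_0$ are the $\xi$-axis and the $\zeta$-axis. Fix a homoclinic orbit of $\gamma$ in $\Lambda$. Orient the axes so that it leaves $O$ along $\zeta>0$ and comes back along $\xi>0$.

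Let $S=S_*$ be a small square centered at $O$ whose boundary misses this orbit. On $S$ the map $P_0$ preserves the signs of $\xi$ and $\zeta$, and contracts $|\xi|$ uniformly. The homoclinic orbit meets $S$ in points $q_k=P^kq_0$, which lie on the positive $\zeta$-axis for $k<0$ and on the positive $\xi$-axis for $k\ge0$. The set $Z=\{O\}\cup\{q_k:k\in\Z\}$ is returning. Take $U=U_0\sqcup U_1$, where:
\begin{itemize}
\item $U_0$ is a neighborhood of $Z\setminus\{q_{-1}\}$ on which $P=P_0$;
\item $U_1$ is a neighborhood of $q_{-1}$ with $U_1\subset\{\zeta>0\}$ and $P(U_1)\subset U_0\cap\{\xi>0\}$.
\end{itemize}
Let $\chi\in C_c^\infty(U_0)$ be non-negative and equal to $1$ near $O$, and put
\[
\Psi:=-\chi\,\xi\zeta .
\]

An orbit segment in $U$ is cut by its visits to $U_1$ into passages through $U_0$. Every passage other than the first and the last starts in $\{\xi>0\}$ and ends in $\{\zeta>0\}$. It therefore stays in the positive quadrant, where $\Psi\le0$. The first and the last passage contribute a bounded amount, because $|\xi|$ decreases geometrically along them. By Lemma~\ref{lem:local}, $f:=\hat\Psi-A\hat H$ has $\beta(f)\le0$ for large $A$. Since $f$ vanishes on $\gamma$, we have $\beta(f)=0$.

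Let $u$ be a $C^1$ sub-action of $f$. As $\Psi=0$ on $Z$, the sequence $u(q_k)$ is non-decreasing by \eqref{eq:sec}. It tends to $u(O)$ in both directions, so it is constant. Thus Lemma~\ref{lem:contact} applies to $O$ and to $(q_k)$. It gives $du_O=0$.

For $n>0$ let $v\in E^u_{q_n}$ satisfy $d\zeta(v)=1$, so that $|v|\le C$. For $k<0$, the vector $DP^{k-n}v$ is tangent to the $\zeta$-axis, and $d\Psi$ annihilates it. For $0\le k<n$ we have
\[
d\Psi_{q_k}=-\chi(q_k)\xi(q_k)\,d\zeta,\qquad\xi(q_k)\asymp\lambda_s^k,\qquad d\zeta(DP^{k-n}v)\asymp\lambda_u^{k-n}.
\]
All the resulting terms have the same sign. If $\chi(q_k)=1$ for $k\ge k_0$, then
\[
|du_{q_n}-du_O|\ge C^{-1}\sum_{k_0\le k<n}\lambda_s^k\lambda_u^{k-n},\qquad\text{while}\quad|q_n-O|\asymp\lambda_s^n .
\]
If $u$ is $C^{1+\theta}$ with $\theta\le1$, the term $k=k_0$ shows that $\theta\le\chi_u/\chi_s$. The same computation on $E^s$ at $q_{-n}$ shows that $\theta\le\chi_s/\chi_u$. If $\lambda_s\lambda_u=1$, the sum equals $(n-k_0)\lambda_s^n$, which gives the last assertion.
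\end{proof}

\begin{proof}[Proof of Theorem~B\,(ii) and (iii)]
Let $\gamma$ be any periodic orbit in $\Lambda$. Consider the periodic orbit that follows a fixed homoclinic excursion twice, with $m$ turns near $\gamma$ after the first excursion and $m+2$ after the second. The numbers of excursions and of turns are both even, so its multipliers are positive. Its exponents tend to those of $\gamma$ as $m\to\infty$.

If $\Lambda$ is balanced, then $\rho=1$ for all periodic orbits, and (iii) follows from Proposition~\ref{prop:loop}.

In (ii), the case $\theta>1$ is contained in (i), which is proved below. So let $\theta_*<\theta'<\theta\le1$. Then $b_n(\theta')\ge1$ for all $n$. Up to bounded errors, the logarithms of the two quantities defining $b_n(\theta')$ are Birkhoff sums of continuous functions, since $E^s$ and $E^u$ are line bundles. A limit of the corresponding empirical measures, averaged along the flow if necessary, is an invariant measure whose mean exponents satisfy $\chi_s\le\theta'\chi_u$ or $\chi_u\le\theta'\chi_s$. Periodic measures are dense among the invariant measures of a basic set \cite{Sig70,Sig72}. Hence $\rho(\gamma)<\theta$ for some $\gamma$, and by the first paragraph we may take its multipliers positive. Proposition~\ref{prop:loop} applies.
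\end{proof}

\begin{rmk}
Clearly $\theta_*\le\rho(\gamma)$ for every $\gamma$. So the proof also shows that $\theta_*=\inf_\gamma\rho(\gamma)$ in this dimension.
\end{rmk}

\subsection{Failure of smoothness in every dimension}\label{sse:all}

The sign argument above is not available in general, because all multipliers may be non-real. We replace the turns around $\gamma$ by a long orbit segment that has no close returns.

A {\bf horseshoe} is a returning set $\Sigma$ in a section $S$ which is locally maximal for $P$, and on which $P$ is conjugate to the shift on $\{0,1\}^\Z$. We identify $\Sigma$ with this shift, and we use two standard properties, valid for a small neighborhood $U$ of $\Sigma$.
\begin{itemize}
\item[(H1)] If $x,y\in\Sigma$ have the same symbols on $[-k,k]$, then these points, and the splittings at them, are $C\lambda^k$-close. Otherwise $|x-y|\ge e^{-C(k+1)}$. Consequently, if $Q\subset\Sigma$ is determined by the symbols on $[-k,k]$, then its indicator function has an extension $\chi_Q\in C_c^\infty(U)$ which is locally constant near $\Sigma$ and satisfies $\|\chi_Q\|_{C^r}\le e^{C_r(k+1)}$ for each $r$.
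\item[(H2)] If $x,\dots,P^{n-1}x\in U$, then some $y=P^ny\in\Sigma$ satisfies $|P^kx-P^ky|\le C(\lambda^k+\lambda^{n-k})$ for $0\le k<n$.
\end{itemize}
Let $\nu$ be the uniform Bernoulli measure on $\Sigma$. Define positive numbers
\[
a_s:=-\lim_{n\to\infty}\frac1n\int\log\|DP^n|E^s\|\,d\nu,\qquad
a_u:=-\lim_{n\to\infty}\frac1n\int\log\|DP^{-n}|E^u\|\,d\nu,
\]
and put $\rho(\Sigma):=\min\{a_s/a_u,\,a_u/a_s\}\le1$.

\begin{prop}\label{prop:unbounded}
Let $\rho(\Sigma)<\alpha<2$, and let $r\ge1$ and $B>0$ be given. There is $\Psi\in C_c^\infty(S)$, vanishing on some periodic orbit of $\Sigma$, such that $\|\Psi\|_{C^r}\le1$, $\beta(\hat\Psi)=0$, and every $u\in C^{1+\alpha}(S_*)$ with $\Psi\le u\circ P-u$ near $\Sigma$ has $\|u\|_{C^{1+\alpha}}\ge B$.
\end{prop}

\begin{proof}
We assume $a_u\le a_s$, so that $\alpha a_s>a_u$. In the other case, the same proof works with $-n$ in place of $n$ and with the roles of $s$ and $u$ exchanged.

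{\bf Step 1: a cluster of typical points.} Fix $L$ with $2^L\ge\dim S+2$. For $x\in\Sigma$, let $x^i$, $1\le i\le2^L$, be the points having the same symbols as $x$ outside $[0,L)$. For $\nu$-almost every $x$, the following hold for all $i$:
\begin{itemize}
\item[(a)] $\|DP^{-n}|E^u_{P^nx^i}\|=e^{-a_un+o(n)}$ as $n\to\infty$;
\item[(b)] $|P^nx^i-P^nx|\le e^{-a_sn+o(n)}$ as $n\to\infty$;
\item[(c)] for all large $m$, no word of length $m$ occurs twice in $x_{[-m^3,m^3)}$.
\end{itemize}
Indeed, (a) is Kingman's theorem, since changing finitely many symbols preserves null sets. For (b), note that $x^i$ is on the stable manifold of $x$, so the direction of the chord from $P^nx$ to $P^nx^i$ approaches $E^s$. Birkhoff's theorem for $P^k$ then bounds the exponential rate of its length by $\frac1k\int\log\|DP^k|E^s\|\,d\nu$, for every $k$. Finally, (c) fails for a given $m$ with probability at most $4m^62^{-m}$, which is summable.

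Fix such an $x$. Let $m$ be large, and put
\[
R:=10m,\qquad n:=m^2,\qquad N:=m^3 .
\]
The points $P^nx^i$ are affinely dependent. After relabeling them, there are numbers $c_i$ with
\begin{equation}\label{eq:aff}
\sum_ic_i=0,\qquad\sum_ic_iP^nx^i=0,\qquad|c_i|\le c_1=1 .
\end{equation}
Choose a linear form $\ell$ of norm $1$ such that the restriction of $\ell\circ DP^{-n}$ to $E^u_{P^nx^1}$ has the same norm as the restriction of $DP^{-n}$.

{\bf Step 2: a subshift with short memory.} Let $\Gamma\subset\Sigma$ consist of all bi-infinite concatenations of the blocks $W_i:=x^i_{[-N,N)}$, together with their shifts. In a concatenation, each position has a \emph{phase} in $\Z/2N\Z$, namely its index in its block.

A word of length $R$ cannot occur in concatenations at two different phases. Indeed, each occurrence meets at most one exceptional place, meaning a junction of two blocks or the run of phases $[0,L)$. If we cut the word at the exceptional places of both occurrences, at most three pieces remain, of total length at least $R-2L$. One of them has length at least $m$, which contradicts (c).

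Let $Y$ be the set of $z\in\Sigma$ such that $z_{[0,R]}$ does not occur in $\Gamma$. Suppose that $z,\dots,P^{k-1}z\notin Y$. Then the phases of the successive subwords of length $R$ of $z_{[0,k+R)}$ increase by one at each step. Since every filling of the phases $[0,L)$ is allowed, $z_{[0,k)}$ occurs in $\Gamma$. It is therefore the initial word of a periodic point of $\Gamma$ having a period between $k$ and $k+4N$.

{\bf Step 3: the function.} Let $Q:=\{z\in\Sigma:z_{[0,R]}=x^1_{[0,R]}\}$. A point of $\Gamma$ belongs to $Q$ exactly when its position $0$ has phase $0$ and lies in a block $W_1$. Put
\[
\psi:=(\ell+c)\chi_Q,
\]
where $c$ is the \emph{largest} number for which $\int\psi\,d\mu\le0$ for all $P$-invariant probability measures $\mu$ on $\Gamma$. Some such measure charges $Q$, so $c$ exists and $|c|\le\sup_S|\ell|$.

By Step 2 and (H1), the sum of $\psi$ along any orbit segment in $\Sigma\setminus Y$ is at most $A_1:=CN\|\psi\|_{C^1}$. Also $\psi=0$ on $Y$. Hence $\psi_1:=\psi-A_1\chi_Y$ has Birkhoff sums bounded above on $\Sigma$, so its sums over periodic orbits of $\Sigma$ are non-positive. By (H2), $\psi_1$ satisfies the hypothesis of Lemma~\ref{lem:local} with $A_2:=C\|\psi_1\|_{C^1}$. Put $\Psi:=\psi_1-A_2H$. Then
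\begin{equation}\label{eq:Psi}
\beta(\hat\Psi)\le0,\qquad\Psi=\psi\text{ near }\Gamma,\qquad\|\Psi\|_{C^r}\le e^{Cm}.
\end{equation}
For $i\ne1$, let $z^i\in\Gamma$ be the periodic repetition of $W_i$, with one copy placed on $[-N,N)$. Its orbit avoids $Q$, so $\Psi$ vanishes near this orbit. In particular $\beta(\hat\Psi)=0$.

{\bf Step 4: orbits with equality.} Let $u\in C^{1+\alpha}(S_*)$ be such that $h:=u\circ P-u-\Psi\ge0$ near $\Sigma$. For $i\ne1$, the sum of $h$ over the orbit of $z^i$ is zero, so $h$ vanishes on it. By Lemma~\ref{lem:contact},
\begin{equation}\label{eq:zero}
du_{P^nz^i}=0,\qquad i\ne1 .
\end{equation}

We claim that $h$ also vanishes on the whole orbit of some $z^1\in\Gamma\cap Q$. If not, compactness gives $k$ and $\kappa>0$ such that $\sum_{|j|\le k}h\circ P^j\ge(2k+1)\kappa$ on $\Gamma\cap Q$. Then every invariant probability measure $\mu$ on $\Gamma$ satisfies
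\[
\int\psi\,d\mu=-\int h\,d\mu\le-\kappa\mu(Q).
\]
So $c$ could be increased by $\kappa$, a contradiction.

The orbit of $z^1$ visits $Q$ only at times divisible by $2N$. By Lemma~\ref{lem:contact}, $du_{P^nz^1}=\ell\circ DP^{-n}+O(\lambda^N)$ on $E^u$. Moreover $z^1$ and $x^1$ have the same symbols on $[-N,N)$. By (H1), replacing $z^1$ by $x^1$ changes the norm of $\ell\circ DP^{-n}|E^u$ by at most $e^{Cn}\lambda^{N-n}$. Since $N/n\to\infty$, property (a) and the choice of $\ell$ give
\begin{equation}\label{eq:lower}
|du_{P^nz^1}|\ge e^{-a_un+o(n)} .
\end{equation}

{\bf Step 5: conclusion.} We have $|P^nz^i-P^nx^i|\le C\lambda^{N-n}$ for all $i$. Expand $du$ at $P^nx$, to order zero if $\alpha\le1$ and to order one if $\alpha>1$. In the sum $\sum_ic_i\,du_{P^nx^i}$, the polynomial parts cancel by \eqref{eq:aff}. Hence \eqref{eq:zero} and (b) give
\[
|du_{P^nz^1}|=\Big|\sum_ic_i\,du_{P^nz^i}\Big|\le\|u\|_{C^{1+\alpha}}\,e^{-\alpha a_sn+o(n)} .
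\]
Here and in \eqref{eq:lower}, the terms $o(n)$ do not depend on $u$. Therefore
\[
\|u\|_{C^{1+\alpha}}\ge e^{(\alpha a_s-a_u)m^2+o(m^2)} .
\]
By \eqref{eq:Psi}, the function $e^{-Cm}\Psi$ has all the required properties when $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~B\,(i)]
Take a periodic orbit $\gamma\subset\Lambda$ and a homoclinic point $q\in\Lambda$ of $\gamma$. Let $S_*$ be centered at $q$, and so small that $\overline{S_*}$ meets the closure of the orbit of $q$ only in $q$. For large $j$, consider the orbits which follow the homoclinic excursion forever in both directions of time, making $2j$ or $2j+1$ turns near $\gamma$ between consecutive excursions. By shadowing and expansivity, they meet $S_*$ in a horseshoe $\Sigma_j$. The sets $\Sigma_j$ are pairwise disjoint, do not contain $q$, and converge to $q$. So they lie in pairwise disjoint sections $S_j\subset S_*$.

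Let $\rho:=\sup_j\rho(\Sigma_j)\le1$. Apply Proposition~\ref{prop:unbounded} to $\Sigma_j\subset S_j$ with $\alpha=\rho+1/j$, $r=j$ and $B=4^j$. Call the resulting function $\Psi_j$, and put
\[
f:=\sum_j2^{-j}\hat\Psi_j\in C^\infty(M).
\]
Then $\beta(f)\le0$ by subadditivity of $\beta$. In fact $\beta(f)=0$, because $f$ vanishes on a periodic orbit through $\Sigma_j$.

Suppose that $f$ has a sub-action $u\in C^{1+\alpha}$ with $\rho<\alpha<2$. Near $\Sigma_j$, the first return maps to $S_*$ and to $S_j$ coincide. So \eqref{eq:sec} gives $2^{-j}\Psi_j\le u\circ P-u$ there. For all large $j$ it follows that
\[
2^j\le\|u\|_{C^{1+\rho+1/j}(S_*)}\le C\|u\|_{C^{1+\alpha}(M)},
\]
which is absurd. Since $\rho\le1$, this proves (i).
\end{proof}

\begin{rmk}
Let $T$ be a hyperbolic toral automorphism with $\dim E^s=1$, in any dimension. Let $-\chi_s$ be its negative exponent and $\chi_u$ its least positive one. Since $\chi_s$ is the sum of the positive exponents, $\theta_*=\chi_u/\chi_s$, and this is also $\rho(\Sigma)$ for every horseshoe. The function $f$ above then has no $C^{1+\theta}$ sub-action for any $\theta>\theta_*$. So the exponent in Theorem~A is optimal for these maps too.
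\end{rmk}

For balanced sets of any dimension, Theorems~A and~B place the threshold of regularity at $C^2$. For a general system in higher dimension they only place it between $C^{1+\theta_*}$ and $C^2$, and we leave its exact value open.

{\bf Question.} Is the exponent $\theta_*$ optimal for every transitive $C^\infty$ Anosov diffeomorphism or flow?

\end{document}
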